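\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\fl}{\operatorname{fl}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\CC}{\mathsf{C}}
\newcommand{\pf}{{\it Proof.} }
\newcommand{\QED}{\hfill Q. E. D.\medskip}

\begin{document}

\title[The singular set of symplectic mean curvature flows]
{The singular set of symplectic and Lagrangian mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Symplectic surface, Lagrangian surface, singular set, mean
curvature flow.}

\begin{abstract}
Let a closed symplectic surface move by mean curvature in a compact
K\"ahler-Einstein surface. We prove that at the first singular time the
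limit surface is smoothly immersed, with locally constant multiplicity,
outside a compact countable set. This set is finite if the K\"ahler angle
is smaller than a universal constant, or if the Gaussian densities are less
than three. The same holds for almost calibrated Lagrangian mean curvature
flows in Calabi-Yau surfaces.
\end{abstract}

\maketitle

Mathematics Subject Classification (2020): 53E10 (primary), 53D12, 49Q15
(secondary).

\section{Introduction}

Let $(M,\omega)$ be a compact K\"ahler-Einstein surface, and let
$\Sigma_t=F_t(\Sigma)$, $0\le t<T$, be closed immersed surfaces in $M$ which
move by mean curvature. The K\"ahler angle $\alpha$ is defined by
$\omega|_{\Sigma_t}=\cos\alpha\,d\mu_t$. The condition $\cos\alpha>0$ is
preserved (\cite{CT}, \cite{CL1}, \cite{Wa1}), and a flow which satisfies it
is called symplectic. Almost calibrated Lagrangian flows in Calabi-Yau
surfaces are a special case. Singularities can form in finite time
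(\cite{Ne}, \cite{HL1}, and \cite{Sz} for closed surfaces). If $T<\infty$,
then $\Sigma_t$ converges to an integral cycle $\Sigma_T$. Before one can
hope to continue the flow, one has to know how large the singular set of
$\Sigma_T$ is.

The expected answer is that singularities are isolated. Neves and Tian
\cite{NT} state this as the aim of a regularity theory for almost calibrated
flows; see also \cite{HL2}. No singularity is of Type I (\cite{CL1},
\cite{Wa1}), and every tangent flow is a finite union of planes with
multiplicities (\cite{CL2}, \cite{Ne}). This does not bound the singular
set, because the tangent flow may be a multiple plane, or may consist of
planes which meet along a line. Brakke's theorem \cite{Br} gives a singular
set of zero area under the hypothesis of unit density.

Han and Li \cite{HL1}, and Neves and Tian \cite{NT}, approached the problem
by trying to rule out translating solitons as Type II blow-ups. However,
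Joyce, Lee and Tsui \cite{JLT} found translating solitons with arbitrarily
small angle, whose blow-down is a pair of planes meeting along a line.
Lotay, Schulze and Sz\'ekelyhidi \cite{LSS1} showed that exact almost
calibrated ancient solutions with such a blow-down must translate. A detailed
picture is now available for Lagrangian singularities whose tangent flow is
a union of transverse planes (\cite{LSS2}, \cite{LS}, \cite{Sz}). In this
paper we estimate the whole singular set. We make no assumption on the
tangent flows or on their multiplicities, and we do not need to exclude
translating solitons.

\vspace{.2in}

\noindent {\bf Definition } {\it A point $x\in M$ is regular if, for some
neighborhood $U$ of $x$ and some $t_1<T$, the immersed flow in
$U\times(t_1,T)$ is a disjoint union of finitely many flows, each of which
converges as $t\to T$ to a smooth embedded disc with constant multiplicity,
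the convergence being smooth when the multiplicity is one. The singular set
$\mathcal S$ consists of the points which are not regular.}

\vspace{.2in}

\noindent {\bf Remark } {\it Outside $\mathcal S$ the limit $\Sigma_T$ is a
smooth immersed surface. If $\Sigma_T$ has multiplicity one almost
everywhere, then $\mathcal S$ is exactly the set where the second
fundamental form blows up.}

\vspace{.2in}

\noindent {\bf Main Theorem 1 } {\it Let $\Sigma_t$, $0\le t<T<\infty$, be a
symplectic mean curvature flow of closed surfaces in a compact
K\"ahler-Einstein surface.
\begin{enumerate}
\item[(i)] The singular set $\mathcal S$ is compact and at most countable.
\item[(ii)] There is a universal $\varepsilon_0>0$ such that $\mathcal S$ is
finite if $\cos\alpha\ge1-\varepsilon_0$ for $t$ near $T$.
\item[(iii)] At an accumulation point of $\mathcal S$, some tangent flow has
two or more distinct planes through a common line, with multiplicities adding
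up to at least three. In particular $\mathcal S$ is finite if all Gaussian
densities at time $T$ are less than three.
\end{enumerate}}

\vspace{.2in}

If the scalar curvature of $M$ is nonnegative, the hypothesis of (ii) only
has to be checked on the initial surface. Some condition on the angle is
necessary for (i): a plane curve which develops a cusp, multiplied by a
line, has a line of singular points \cite[Example 1.1]{NT}. We do not prove
that $\mathcal S$ is always finite, and we do not exclude smooth sheets of
higher multiplicity in $\Sigma_T$. Both questions remain open.

For Lagrangian flows the result reads as follows. No exactness or
rationality is assumed.

\vspace{.2in}

\noindent {\bf Main Theorem 2 } {\it Let $\Sigma_t$, $0\le t<T<\infty$, be an
almost calibrated Lagrangian mean curvature flow of closed surfaces in a
compact Calabi-Yau surface, with Lagrangian angle $\theta$. Then
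$\mathcal S$ is compact and at most countable. It is finite if
$\cos\theta\ge1-\varepsilon_0$ on $\Sigma_0$, or if all Gaussian densities at
time $T$ are less than three.}

\vspace{.2in}

These theorems are parabolic relatives of the theorems of Almgren \cite{Al}
and Chang \cite{Ch} on area minimizing surfaces. For stationary integral
varifolds, a codimension one bound for the singular set appears in the recent
preprint \cite{OA}. We use none of these results.

The proof has three ingredients. In Section 4 we prove a unique continuation
theorem for flows near a multiple plane. It borrows the center manifold and
the frequency function from Almgren (see also \cite{DS}), the parabolic
frequency from Poon \cite{Po}, and convex weights from the theory of Carleman
estimates \cite{EF}. Brena and Decio \cite{BD} proved an analogous statement
for area minimizing currents. In Section 5 we show that sheets which are
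holomorphic for different complex structures cannot be joined by thin necks,
however fast the necks move. The closest earlier result is Neves' theorem
\cite[Theorem B]{Ne}, which concerns almost every time slice of a rational
Lagrangian flow. We need a statement for all times, and our proof is
different. In Section 6 these two results show that $\mathcal S$ contains no
continuum. The third ingredient, the finite topology of $\Sigma$, then gives
the theorems.

\section{Preliminaries}

We begin with notation and with some consequences of the symplectic
condition. For $X=(x,t)$ let $P_r(X)=B_r(x)\times(t-r^2,t)$. Integrals
$\int$ and $\iint$ are taken over the flow, with respect to $d\mu_t$ and
$d\mu_t\,dt$, unless the context says otherwise. The evolution equation of
$\cos\alpha$ and Huisken's monotonicity formula \cite{Hu} give a $\delta>0$
such that, on $[0,T)$ and for $r\le1$,
\begin{equation}\label{basic}
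\cos\alpha\ge\delta,\qquad \mu_t(B_r)\le\delta^{-1}r^2,\qquad
\iint_{P_r}|H|^2\le\delta^{-1}r^2 .
\end{equation}
This is our only use of the Einstein condition. Constants $C,c>0$ may depend
on $\delta$ and $M$. The {\it rescaling about $x$ by $r$} is the flow in the
metric multiplied by $r^{-2}$, in normal coordinates at $x$, with time
$r^{-2}(t-T)$. In a rescaling we write $\tau=-t$.

The flow over an open set $\mathcal O$ of space-time is the set of
$(q,t)\in\Sigma\times[0,T)$ with $(F_t(q),t)\in\mathcal O$. A {\it part} is
an open and closed subset of it, and a {\it splitting} is a partition into
finitely many numbered parts. The images of different parts may intersect. A
{\it local flow} is a part over a set $U\times(t_1,T)$.

The localized monotonicity formula applies to each part (see \cite{Ec}). If
$\rho_X$ is the two-dimensional backward heat kernel centered at a point $X$
of the part, then every smooth $v\ge0$ satisfies
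\begin{equation}\label{mean}
v(X)\le Cr^{-4}\iint_{P_r(X)}v
+C\iint_{P_r(X)}\rho_X\big((\partial_t-\Delta)v\big)_+ .
\end{equation}
A local flow has an upper semicontinuous Gaussian density $\Theta(x)$ at time
$T$. It is smooth up to time $T$ near points with $\Theta=1$, by White's
theorem \cite{Wh}. We say that it {\it splits at $x$} if near $(x,T)$ it is a
disjoint union of two parts which both have positive density at $x$.

Call an integral cycle $Z$ in an open set {\it positive} if $\omega\ge\delta$
on almost all of its tangent planes. Time slices of parts are positive, and
positivity passes to weak limits. Stokes' theorem bounds the integral of
$\omega$ over a region in a small ball by $C$ times the square of the length
of its boundary. Hence
\begin{equation}\label{lower}
\|Z\|(B_r(x))\ge cr^2\quad(x\in\operatorname{spt}Z),\qquad
\|\varphi\|_{L^2(\Sigma_t)}\le C\|\nabla\varphi\|_{L^1(\Sigma_t)}
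\end{equation}
for $\varphi$ supported over a small ball. In particular, weak convergence of
positive cycles implies local Hausdorff convergence of the supports. By
(\ref{basic}) the slices are H\"older continuous in $t$ in the local flat
norm, uniformly under rescaling. So each local flow has a {\it limit} at time
$T$. It is a positive cycle with support $\{\Theta>0\}$.

\begin{lemma}\label{unique}
(a) Suppose that two splittings over a neighborhood of
$\{|x-x_0|^2\le5(t_0-t),\ t_1\le t\le t_0\}$ agree at time $t_1$. Then they
agree at the points over $(x_0,t_0)$.

(b) Suppose that a sequence of slices has two splittings, and that in both
the $j$-th part converges to a multiple of a smooth surface $C_j$, where
$C_j\cap C_l$ is nowhere dense in $C_j$ for $j\ne l$. Then the splittings
eventually agree over each compact set.
\end{lemma}

\pf The intersection of the $j$-th part of one splitting with the $l$-th part
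of the other is a part. For (a), apply the minimum principle on it to
$|x-x_0|^2+5t$. For (b), its limit vanishes by the constancy theorem when
$j\ne l$, and we use (\ref{lower}). \QED

Let $e_1,\dots,e_4$ be an oriented orthonormal frame with $e_1,e_2$ an
oriented basis of $T\Sigma_t$. The forms
$$J=e^{12}+e^{34},\qquad J'=e^{13}+e^{42},\qquad J''=e^{14}+e^{23}$$
span $\Lambda^+$, and we declare them to be an oriented orthonormal basis. We
call $J$ the {\it phase}. It is the K\"ahler form of the complex structure
$J_{\Sigma_t}$ of \cite{CL1} and \cite{HL1}. A self-dual form $\gamma$
restricts to $\langle\gamma,J\rangle d\mu$, so
$\langle\omega,J\rangle\ge\delta$. In terms of the second fundamental form,
$$\nabla_iJ=(A^4_{i1}+A^3_{i2})J'+(A^4_{i2}-A^3_{i1})J''.$$
This formula and the Codazzi equation give (cf. \cite{Wa2})
\begin{equation}\label{J}
\iota_H\gamma|_{\Sigma_t}=\langle\gamma,*\nabla J-J\times\nabla J\rangle,
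\qquad (D_t-\Delta)J=|\nabla J|^2J+\mathcal R ,
\end{equation}
where $\gamma$ is self-dual, and $\mathcal R$ is a smooth function of the
tangent plane, linear in the curvature of $M$.

In a local frame of $\Lambda^+$ the phase lies in a compact cap inside an
open hemisphere. For $J_0$ in the cap put
$\Phi(J)=\exp(C|\tilde J-\tilde J_0|^2)-1$, where the tilde denotes central
projection. Since this projection maps geodesics to lines, $\Phi$ is strictly
convex for large $C$. It is comparable to $|J-J_0|^2$.

The next lemma is known for a fixed center (\cite{CL2}, \cite{Ne}).

\begin{lemma}\label{cone}
Consider rescalings of a local flow about $x_i$ by $r_i\to0$. Suppose that
their Gaussian ratios at the origin tend to the same number $Q$ at every
scale. Then a subsequence converges for $t\le0$ to a static sum
$\sum m_jP_j$ of symplectic planes through $0$, with $\sum m_j=Q$. Moreover
$\iint|\nabla J|^2\to0$ on compact subsets of $\{t<0\}$.
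\end{lemma}

\pf By \cite[Theorem 7.1]{Il}, a subsequence converges to a self-shrinking
integral Brakke flow, and for almost every $t$ a further subsequence of the
slices converges as varifolds. By (\ref{J}), $\int\Phi(J)\rho$ is monotone up
to $o(1)$, and by self-similarity its limit is constant. Hence $\nabla J$ and
$H$ tend to zero in $L^2_{loc}$. The limit is a stationary cone, so it
consists of finitely many planar sectors \cite{AA}. For any smooth $g$, the
slices weighted by $g(J)$ have boundaries which tend to zero at almost every
time. Thus the sectors with a given phase form a cycle. Distinct planes with
the same phase have no common line, so the sectors fill whole planes with
constant multiplicity. \QED

In particular $\Theta$ is integer valued, and the tangent flows at time $T$
are the tangent cones of the limit.

\section{Properties of flows near a smooth flow}

Let $(z,w)\in\R^2\times\R^2$ be normal coordinates on a small ball. A {\it
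reference flow} on $P_r(X)$ is a mean curvature flow $S_t$, smooth up to the
final time, which is a graph $w=s(z,t)$ and has small $C^3$ norm when
$P_r(X)$ is rescaled to $P_1$. It satisfies interior estimates of all orders.
So does the difference of two such graphs, which solves a linear parabolic
system. By the contraction principle, a nearly flat graph which solves the
equation up to a small error $f$ lies, on a smaller cylinder, within
$C\|f\|_{C^1}$ of an exact solution. For a local flow put
$$\fl(x,r)=\inf_S\ \sup_{P_r(x,T)}\operatorname{dist}(\,\cdot\,,S_t),$$
where $S$ runs over the reference flows and the supremum is over the points of
the local flow. We call $x$ {\it infinitely flat} if $\fl(x,r)=O(r^m)$ for all
$m$.

Around $S_t$ we use moving Fermi coordinates $(y,h)$, where $y$ is a
coordinate on $S_t$ and $h\in\R^2=\mathbf C$. If $B$ is the velocity of the
coordinates, the flow has normal velocity $V=H-B^\perp$ in them. Put
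$e=|h|+|\nabla h|$. We trivialize $\Lambda^+$ so that the phase of $S$ is a
constant $J_0\in S^2$. Let $\kappa$ bound the $C^{10}$ distance of all these
data from those of a static plane in $\R^4$.

A smooth function of position, time and tangent plane which vanishes on $TS$
is $O(e)$. It is $O(\kappa e)$ if it vanishes identically for the static
plane. (Orientations are checked in the next proof.) Applying (\ref{J}) to
both $\Sigma_t$ and $S_t$, we therefore get
\begin{equation}\label{rel}
\begin{aligned}
(\partial_t-\Delta)h&=O(\kappa e),\\
(\partial_t-\Delta)J&=|dJ|^2J+O(\kappa(|dJ|+e)),\\
\iota_V\gamma|_{\Sigma_t}&=\langle\gamma,*dJ-J\times dJ\rangle
+O(\kappa e|\gamma|)\qquad(\gamma\in\Lambda^+).
\end{aligned}
\end{equation}
In particular $|V|\le C(|dJ|+e)$.

A part lying over a connected open set of $(y,t)$ has a {\it degree} over $y$.
If the degree is $Q\ge1$, its {\it average} $\bar w(z,t)$ is $1/Q$ times the
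sum of the values of $w$ over $(z,t)$, counted with the sign of the Jacobian
of $z$.

\begin{proposition}\label{est}
There is $p\in(2,3)$ with the following property. Put $\nu=1-2/p$, and suppose
that $|h|\le E$ on $P_1$, with $E$ small. Then on any fixed smaller cylinder
$P_r$:
\begin{enumerate}
\item[(a)] $|J-J_0|\le CE$ and $\iint(|dJ|^2+|V|^2)\le CE^2$.
\item[(b)] $\sup_t\int e^p\le CE^p$, and hence
$\iint_{P_\ell(X)}\rho_Xe^2\le CE^2\ell^{2\nu}$.
\item[(c)] Over a parabolic cube of size $\ell\ge E$ in the variables $(y,t)$,
the flow splits into at most $C$ parts, on each of which
$\operatorname{osc}h\le CE\ell^\nu$.
\item[(d)] If the degree is positive, there is a solution $s'$ with
$\|s'-s\|_{C^k}\le C_kE$ and $\|\bar w-s'\|_{L^1}\le CE^2$.
\end{enumerate}
\end{proposition}

\pf (a) The first equation in (\ref{rel}) does not involve orientations. It
gives $(\partial_t-\Delta)|h|^2\le-|\nabla h|^2+C|h|^2$, so
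$\iint e^2\le CE^2$. Thus $S$ is symplectic for one orientation, which we
choose. Since $-TS$ is then far from all symplectic planes,
$|T\Sigma_t-TS|\le Ce$, and the other equations in (\ref{rel}) hold. For large
$C_1$ the function $v=\Phi(J)+C_1|h|^2$ satisfies
$$(\partial_t-\Delta)v\le-c(|dJ|^2+e^2)+CE^2,\qquad \iint v\le CE^2 .$$
Now use (\ref{mean}), and integrate against a cutoff.

(b) The tangent planes are $J$-invariant, and $dh$ is $J_0$-linear up to
$O(|h|)$. So (a) gives $|\bar\partial h|\le CE$ on $\Sigma_t$, that is,
$|\nabla h|^2d\mu\le2\,dh_1\wedge dh_2+CE^2d\mu$. The integral of
$dh_1\wedge dh_2$ over a region is at most the square of the integral of
$|\nabla h|$ over its boundary. Choosing a radius in $(r,2r)$ by the coarea
formula, we get, for all small ambient balls,
$$\int_{B_r}|\nabla h|^2\le Cr^{-2}\Big(\int_{B_{2r}}|\nabla h|\Big)^2+CE^2r^2 .$$
The measure $\mu_t$ is doubling by (\ref{basic}) and (\ref{lower}), and sheets
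have the same tangent plane almost everywhere on their intersection. Gehring's
lemma for doubling measures \cite[Theorem 3.3]{ZG} improves such a reverse
H\"older inequality for $|\nabla h|+E$ from the exponent $2$ to some $p>2$.
The second estimate follows from H\"older's inequality.

(c) Let $X$ lie over the cube, and let $g$ be a bump function of radius
$\beta$ with $g(h(X))=1$. By (\ref{mean}) and (b),
$$1\le C\ell^{-4}\iint_{P_\ell(X)}g(h)
+C\beta^{-2}E^2\ell^{2\nu}+C\beta^{-1}E\ell^{\nu}.$$
If $\beta$ is a large multiple of $E\ell^\nu$, then $\iint g(h)\ge c\ell^4$.
By (\ref{basic}), at most $C$ such bumps have disjoint supports. So the values
of $h$ lie in $C$ discs of radius $2\beta$, and the components of their union
define the parts.

(d) Use the first variation formula
$\int H\cdot Y=-\int\operatorname{div}_{\Sigma_t}Y$ with
$Y=\varphi(z,t)\cdot\partial_w$. Expand both integrands to first order about
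$S$, in position, tangent plane and velocity. The terms of order zero cancel.
By Stokes' theorem the linear terms depend only on $\bar w-s$. The remainder
is $O((|\varphi|+|D\varphi|)(e^2+|V|^2))$. Hence
$\mathcal L(\bar w-s)=\mu_0+\partial_i\mu_i$, where $\mathcal L$ is the
linearized equation at $s$ and the measures $\mu_i$ have mass at most $CE^2$.
By the Gaussian bounds for the fundamental solution of $\mathcal L$ and its
gradient, this equation has a solution of $L^1$ norm at most $CE^2$. Subtracting
it from $\bar w-s$ leaves a solution of $\mathcal Lv=0$ with
$\|v\|_{C^k}\le C_kE$. Then $s+v$ solves the nonlinear equation up to $O(E^2)$,
and we correct it. \QED

Now take rescalings of a local flow about $x_i$ by $r_i\to0$ which converge to
a plane of multiplicity $Q\ge1$. Suppose that there are reference flows which
converge smoothly to this plane, and $E_i\to0$, such that
$\limsup_i\sup_{P_R}|h|/E_i\le CR^d$ for all $R\ge1$. By (\ref{lower}) and (b),
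a part which is nonempty over a fixed compact subset of its domain has positive
degree for large $i$. So by (c), a subsequence of $h/E_i$ converges locally
uniformly to a H\"older continuous $Q$-valued function $u$ on
$\R^2\times(-\infty,0]$, whose multiplicities are the degrees of the parts. By
(d) we can change the reference flows so that $u$ has average zero. We then call
$u$ a {\it blow-up} with {\it amplitude} $E_i$. Its {\it growth rate} is
$\limsup_{R\to\infty}\log\sup_{P_R}|u|/\log R$.

Let $\psi\in\mathbf C$ be the component of $(J-J_0)/E_i$ orthogonal to $J_0$,
identified with a complex number by means of $(dy_1+i\,dy_2)\wedge dh$. It is
bounded. By (\ref{rel}) and Proposition \ref{est}, in $L^1_{loc}$,
\begin{equation}\label{psi}
\psi=(\partial_2-i\partial_1)h/E_i+o(1),\qquad
V/E_i=(\partial_2+i\partial_1)\psi+o(1).
\end{equation}
Here $\partial_1,\partial_2$ are derivatives along an orthonormal tangent frame
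which is within $O(e)+o(1)$ of the coordinate frame.

\begin{lemma}\label{blow}
(a) Suppose that the rescalings converge to a multiple plane, that $E_i\to0$,
and that $\fl(x_i,Rr_i)\le CE_ir_iR^d$ for each $R\ge1$ and large $i$. Then
there is a blow-up with amplitude $E_i$ and growth rate at most $d$. It is
nonzero if $\fl(x_i,r_i)\ge cE_ir_i$.

(b) Where a blow-up consists of disjoint single-valued sheets $u_j$, these are
caloric, and $\psi$ converges locally uniformly to
$(\partial_2-i\partial_1)u_j$ on the corresponding parts.
\end{lemma}

\pf (a) For each $R$, Proposition \ref{est}(d) gives reference flows on $P_R$
for which the limit has average zero. On $P_{R'}$, $1\le R'\le R$, its values
differ from each other by at most $CR'^d$, so they are bounded by $CR'^d$. Let
$R\to\infty$ slowly. If $u=0$, then $\fl(x_i,r_i)=o(E_ir_i)$.

(b) By Proposition \ref{est}(d), each part is within $o(E_i)$ of a solution
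$s_j'$, and $(s_j'-s)/E_i\to u_j$ smoothly. Apply Proposition \ref{est}(a) with
$s_j'$ as the reference flow. \QED

\section{Frequency and unique continuation}

In the next proposition $S_t$ need not be a mean curvature flow. It is a smooth
family of graphs with bounded derivatives and normal velocity $H_S+f$. Let $g_S$
be its metric, and let $\Omega_S$ be its area form, pulled back by $y$. We use
the relative energy (compare \cite{FHLS})
$$\mathbf e=(1+H_S\cdot h)\,d\mu-\Omega_S .$$
Let $G(y,t)$ be a smooth positive function times the eighth power of a cutoff in
$y$. Put $\xi=\nabla^S\log G$, and choose functions $b\ge1$ and $\eta$ with
$$|\xi|^2+|\nabla^S\xi|+\frac{|G_t|}G+\frac1\tau\le b^2,\qquad
\frac{|G_t+\Delta_SG|}G+\Big|\nabla^S\xi+\frac{g_S}{2\tau}\Big|\le\eta .$$
Norms and inner products are those of $L^2(G\,d\mu_t)$. With
$\mathbf h=(h\cdot\partial_h)^\perp$, define
$$I=\|h\|^2,\quad D=2\int G\,\mathbf e,\quad n=\frac DI,\quad N=2\tau n,\quad
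U=V-\xi^\perp+n\mathbf h .$$
The error terms will be
\begin{align*}
\mathcal E_1&=\int G|h|\big(\eta|h|+\kappa e+\kappa b|h|\big),\\
\mathcal E_2&=\int G\big(\eta e^2+\kappa(e+b|h|)(be+|V|)\big),\\
\mathcal E_3&=\int Gb^2\big(e^3+e^2|V|+|h||V|^2+|f|(e+|V|)\big).
\end{align*}

\begin{proposition}\label{freq}
Where $I>0$ we have, with $'=d/dt$,
\begin{align}
D&=\|\nabla h\|^2+O\Big(\int G(\kappa|h|e+e^3)\Big),\label{f1}\\
I'&=-2D+O(\mathcal E_1+\mathcal E_3),\label{f2}\\
\frac{I}{2\tau}N'&=-2\|U\|^2
+O\big(|n|\mathcal E_1+\mathcal E_2+(1+n^2)\mathcal E_3\big).\label{f3}
\end{align}
\end{proposition}

\pf The area element of $\{h=\mathrm{const}\}$ is
$(1-H_S\cdot h+O(\kappa|h|^2))\Omega_S$. So the density of $\mathbf e$ is a
smooth function of position, time and tangent plane which vanishes to second
order on $TS$. It equals $\frac12|\nabla h|^2+O(\kappa|h|e+e^3)$. This gives
(\ref{f1}).

Differentiate $I$, and use the first variation formula with the vector fields
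$|h|^2G\xi$ and $G\,h\cdot\partial_h$. In the latter the term $H_S\cdot h$
cancels, because
$\operatorname{div}_{\Sigma_t}(h\cdot\partial_h)
=|\nabla h|^2-H_S\cdot h+O(\kappa|h|e+e^3)$.
Modulo $O(\mathcal E_1+\mathcal E_3)$ we get
$$I'\equiv\int G_t|h|^2+2\langle V,\mathbf h\rangle,\qquad
\int|h|^2\Delta_SG\equiv2\langle\xi^\perp,\mathbf h\rangle,\qquad
\langle V-\xi^\perp,\mathbf h\rangle\equiv-D .$$
Therefore
\begin{equation}\label{f4}
I'\equiv2\langle V-\xi^\perp,\mathbf h\rangle\equiv-2D ,
\end{equation}
which proves (\ref{f2}).

The form $\varphi(y)\Omega_S$ is closed. So the first variation of
$\int\varphi\,\mathbf e$ in a direction $Y$ is
$$\int(1+H_S\cdot h)\,Y^\perp\cdot(\overline\nabla\varphi-\varphi\tilde H),
\qquad \tilde H=H-\big(\overline\nabla\log(1+H_S\cdot h)\big)^\perp ,$$
where $\overline\nabla$ is the ambient gradient. Note that
$\tilde H=V+O(\kappa e+|f|)$. The partial derivatives of the density of
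$\mathbf e$ in $t$ and $y$ are $O(\kappa e^2)$. Take first $Y=V$ and
$\varphi=G$. Then take $Y=G\xi$ and $\varphi=1$, and compute this variation also
directly, as a change of the variable $y$. Modulo
$O(\mathcal E_2+\mathcal E_3)$ we get
\begin{align*}
\tfrac12D'&\equiv\int G_t\,\mathbf e+\langle V,\xi^\perp-V\rangle,\\
-\langle V,\xi^\perp\rangle&\equiv\int\Delta_SG\,\mathbf e
-\int(\nabla^S)^2G(\nabla h,\nabla h)
\equiv\int\Delta_SG\,\mathbf e-\|\xi^\perp\|^2+\frac D{2\tau}.
\end{align*}
Hence $D'\equiv D/\tau-2\|V-\xi^\perp\|^2$. Insert this and (\ref{f4}) in
$IN'/2\tau=D'-D/\tau-nI'$ and complete the square. \QED

Put $G_0=\tau^{-1}e^{-|y|^2/4\tau}$. Let $\mathsf p_k(y_2,t)$ be the caloric
polynomial with $\mathsf p_k(y_2,0)=y_2^k$. For $t<0$ it is a rescaled Hermite
polynomial, so its zeros are simple.

\begin{proposition}\label{model}
Let $\mathcal B$ be a nonempty set of nonzero blow-ups which vanish at the
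origin. Suppose that it is closed under parabolic dilations, positive multiples,
and nonzero limits with uniform polynomial bounds. Suppose also that each
$u\in\mathcal B$ has a translate $u(\cdot+y_0,\cdot)\in\mathcal B$ with
$y_0\ne0$. Then the least growth rate in $\mathcal B$ is attained and is an
integer $k\ge1$. After a rotation, every $u\in\mathcal B$ with this growth rate
consists of sheets
\begin{equation}\label{sheets}
a_j\,\mathsf p_k(y_2,t),\qquad j=1,\dots,m,
\end{equation}
with multiplicities $m_j$, where $m\ge2$ and the $a_j\in\mathbf C$ are distinct.
\end{proposition}

\pf Let $u$ be any nonzero blow-up, and put $I_u(\tau)=\int|u|^2G_0\,dy$. Apply
Proposition \ref{freq} along the sequence, with $G_0$ cut off at a radius which
tends to infinity slowly. Here $f=0$ and $\kappa\to0$. By Proposition \ref{est}
the errors are $o(E_i^2)$ in $L^1_{loc}(dt)$. Thus $\log I_u$ is a convex function
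of $\log\tau$ where $I_u>0$, and so $I_u>0$ everywhere. If $I_u=c\tau^k$, then
(\ref{f3}) gives
\begin{equation}\label{hom}
2tV+y\cdot\nabla h-kh=o(E_i)\quad\mbox{in }L^2_{loc}(\{t<0\}).
\end{equation}

Let $k$ be the infimum of the growth rates. If $u$ has growth rate less than
$k+\varepsilon$, dilate it at a maximum point of
$R^{-k-\varepsilon}\sup_{P_R}|u|$ on $[1,\infty)$ and normalize. Letting
$\varepsilon\to0$ shows that $k$ is attained. Let $u$ attain it. The slope of
$\log I_u$ is at most $k$. If it were less than $k$ somewhere, then
$r^{-k'}\sup_{P_r}|u|$ would be unbounded as $r\to0$ for some $k'<k$. Dilating at
scales where this quantity exceeds its values at all larger scales up to $1$, we
would get an element of $\mathcal B$ with growth rate at most $k'$. So
(\ref{hom}) holds, and it also holds with center $y_0$. Put $y_0$ on the
$y_1$-axis. Subtracting the two identities gives $\partial_1h=o(E_i)$ in
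$L^2_{loc}$.

Let $M_{jl}(y,t)$ be the weak limit of the push-forward by $y$ of
$(h/E_i)^j\psi^l\,dy_1\wedge dy_2$. The $M_{j0}$ are the power sums of $u$. By
Stokes' theorem, they are independent of $y_1$ and homogeneous of degree $jk$.
Moreover (\ref{psi}) and (\ref{hom}) give
$$(\partial_2+i\partial_1)M_{jl}
=jM_{j-1,l+1}+\frac l{2t}\big(kM_{j+1,l-1}-y_2M_{jl}\big).$$
For fixed $j+l$ this is an elliptic system with analytic coefficients, so the
power sums of $u(\cdot,-1)$ are real analytic.

On an interval where the number of distinct values of $u(\cdot,-1)$ is maximal,
Lemma \ref{blow}(b) shows that these values solve
$u_j''-\frac12y_2u_j'+\frac k2u_j=0$. They extend to entire solutions, and by the
analyticity of the power sums these are the values of $u(\cdot,-1)$ everywhere. A
nonzero solution of polynomial growth exists only for integer $k$, and it is a
multiple of $\mathsf p_k(\cdot,-1)$. Finally $k\ge1$ because $u$ vanishes at the
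origin, and $m\ge2$ because $u$ has average zero. \QED

\begin{lemma}\label{trace}
Suppose that all tangent flows of a local flow at $x$ are multiple planes, and
that $x$ is not infinitely flat. Then there is a blow-up about $x$, with
$E_i\ge r_i^d$ for some $d$, such that $u(\cdot,0)$ is not identically zero.
\end{lemma}

\pf We have $\fl(x,r)=o(r)$, while $r^{-d}\fl(x,r)$ is unbounded for some $d$.
Choose $r_i\to0$ at which this quantity tends to infinity and is at least half of
its supremum over larger scales. Lemma \ref{blow}(a) gives a nonzero blow-up. If
there were nonzero blow-ups vanishing at $t=0$, the set of all of them would
satisfy the hypotheses of Proposition \ref{model}. But the sheets (\ref{sheets})
do not all vanish at $t=0$. \QED

\begin{proposition}\label{uc}
Suppose that $x_0$ is an infinitely flat point of a local flow, with
$\Theta(x_0)>0$. Then near $x_0$ the limit is a constant multiple of a smooth
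embedded disc, and all points of this disc are infinitely flat.
\end{proposition}

\pf Take $(x_0,T)$ as the origin. The reference flows at consecutive dyadic scales
$r$ differ by $O(r^m)$ for all $m$. So their derivatives on $P_{r/2}$ are bounded
independently of $r$, and their tangent planes converge, say to $\{w=0\}$. Fix a
large $m_0$, then a small $a_0$, then a small $\ell_0$, and put
$$m_j=m_0+j,\qquad \ell_{j+1}=\ell_j^{5/4},\qquad
a_{j+1}=(1-3\ell_j^{1/4})a_j\ge a_0/2 .$$
We prove the following by induction.

\smallskip
$(*)_j$ {\it There is a metric $g_j$ near $0\in\R^2$ such that, for each $z$ in the
$g_j$-ball $\mathcal D_j$ of radius $a_j$, the flow over $P_{\ell_j}(z,0)$ is within
$\ell_j^{m_j}$ of a reference flow. The first $20$ derivatives of this reference
flow are bounded independently of $j$, and its metric is within $\ell_j$ of $g_j$.}
\smallskip

This suffices, because all derivatives of these reference flows then converge
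uniformly as $j\to\infty$. The case $j=0$ is clear. Assume $(*)_j$, and write
$\ell=\ell_j$ and $a=(1-\ell^{1/4})a_j$. Exponents denoted by $C$ will not depend on
$m_0$.

{\it Step 1. A center manifold.} Consider the region $0<\tau<a\ell^2$, with
$z\in\mathcal D_j$ if $\tau\ge\ell^{20}$, and $|z|\le\tau^{1/4}$ otherwise. Cover it,
with bounded overlap, by parabolic cubes $\CC$ of radius about $\tau$ and duration
about $\tau^2$. Let $E_\CC$ be the least distance of the flow from a reference flow
over $4\CC$. Let $\hat E_\CC$ be the maximum of these numbers over the cubes which
meet $100\,\CC$. By $(*)_j$ and the infinite flatness of $x_0$,
\begin{equation}\label{small}
\hat E_\CC\le\tau^{m_0/30}.
\end{equation}
Proposition \ref{est}(d) gives solutions $s_\CC$ over $2\CC$ which are within
$\tau^{-C}E_\CC^2$ of $\bar w$ in $L^1$. On overlaps they differ by at most
$\tau^{-C}\hat E_\CC^2$ in $C^{20}$. Join them by a partition of unity. The resulting
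graph $S$ has $20$ bounded derivatives, and $|f|_{C^1}\le\tau^{-C}\hat E_\CC^2$. We use
Fermi coordinates around $S$, with $y$ the normal coordinates of $S_t$ centered over
$z=0$. Correcting $S$ to an exact solution and applying (\ref{mean}), we get
\begin{equation}\label{EC}
E_\CC^2\le\tau^{-C}\Big(\iint_{16\CC}|h|^2+\hat E_\CC^4\Big).
\end{equation}

{\it Step 2. The weight.} A dot denotes the derivative in $\sigma=-\log\tau$. Put
$$\Lambda_0=\frac{a^2}4\int_\tau^\infty\frac{d\tau_1}{\tau_1(\tau_1^{1/4}+\ell)^4},
\qquad \Lambda=(1-\ell^{1/2})\Lambda_0-\ell^{-2},\qquad R=2\sqrt{\tau\Lambda_0}.$$
With $\vartheta=\tau^{1/4}/(\tau^{1/4}+\ell)$, one has
$\ddot\Lambda_0=\vartheta\dot\Lambda_0$, $\tau\dot\Lambda_0=a^2\vartheta^4/4$ and
$1\le\dot\Lambda_0\le\Lambda_0\le C\dot\Lambda_0\log(2/\vartheta)$. Hence
\begin{equation}\label{convex}
\tau\le R\le R\Lambda_0\le Ca\,\ddot\Lambda .
\end{equation}
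Also $R\le a$, and $R\ll\tau^{1/4}$ for $\tau\le2\ell^{20}$. So $\{|y|\le R\}$ lies well
inside the region of Step 1. Let $G$ be $G_0$, cut off in the layer
$R-\tau\le|y|\le R$. The weight $W=e^\Lambda G_0$ changes by a bounded factor between
neighboring cubes. It is at most $1$ where $|y|\ge R-C\tau$, and also where
$\tau\ge a^2\ell^2$.

{\it Step 3. We claim that $e^\Lambda I\le1$.} As $\tau\to0$, $e^\Lambda$ grows like a
power of $1/\tau$, whereas $I$ and $E_\CC$ decay faster than any power. If the claim
fails, $e^\Lambda I$ therefore has a maximum $\mathcal K>1$, at some $\sigma_0$ with
$\tau<a^2\ell^2$. Multiply (\ref{EC}) by $\tau^CW$, take the supremum over the cubes,
and absorb the last term by (\ref{small}). This gives
$$W\hat E_\CC^2\le\tau^{-C}\mathcal K .$$
By Proposition \ref{est}, each term of $\mathcal E_3$ contributes at most
$\tau^{-C}G_0\hat E_\CC^{1+p/2}$ on a cube, after integration in time. Since $p>2$,
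(\ref{small}) shows that the integral of $e^\Lambda\mathcal E_3$ over
$|\sigma-\sigma_0|\le1$ is at most $\tau^{m}\mathcal K$, where $m\to\infty$ with $m_0$.
The same holds for the contribution of the cutoff layer to $\mathcal E_1$ and
$\mathcal E_2$. For the terms without $V$ these bounds hold at each time.

Put $q=\Lambda+\log I$ and $\beta=\dot\Lambda-N$. Consider the $\sigma$ with
$|\sigma-\sigma_0|\le1$ and $q\ge q(\sigma_0)-1$. There $|n|\le\tau^{-C}$. Outside the
cutoff layer we may take $b=C\sqrt{\Lambda_0/\tau}$ and $\eta=Cb$, because $y$ are
normal coordinates. With $\lambda^2=b^2+|n|$, (\ref{f1}) gives
$\|e\|\le C\lambda\sqrt I$ and $\|V\|\le\|U\|+C\lambda^2\sqrt I$. Apart from the terms
already estimated,
$$\mathcal E_1\le C\lambda I,\qquad \mathcal E_2\le C\lambda^3I+C\lambda\sqrt I\,\|U\| .$$
Note that $\tau\lambda^2\le C(\Lambda_0+|\beta|)$. Thus (\ref{f2}), (\ref{f3}) and
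(\ref{convex}) give, up to errors of integral at most $\tau$,
$$|\dot q-\beta|\le\tfrac12|\beta|+CR,\qquad
\dot\beta\ge\ddot\Lambda-CR\Lambda_0\ge\tfrac12\ddot\Lambda
\quad\mbox{when }|\beta|\le\Lambda_0 .$$
Let $2c_0$ be the minimum of $\ddot\Lambda$ on $|\sigma-\sigma_0|\le1$. If
$\beta(\sigma_0)\ge0$, then $\beta(\sigma_0+x)\ge c_0x-C\tau$, and so
$$q(\sigma_0+x)\ge q(\sigma_0)+\tfrac14c_0x^2-CR,\qquad 0\le x\le1 .$$
The right side stays above $q(\sigma_0)-1$. By (\ref{convex}) it exceeds $q(\sigma_0)$ at
$x=1$, which is impossible. If $\beta(\sigma_0)<0$, we argue in the same way with
$\sigma_0-x$. This proves the claim.

{\it Step 4.} For $\ell_{j+1}^2\le\tau\le4\ell_{j+1}^2$ we have
$\Lambda\ge(1-C\ell^{3/8})a^2/4\tau$. By Step 3, the integral of $|h|^2$ over
$\{|y|\le(1-\ell^{1/4})a\}$ is at most $e^{-1/\ell}$ at these times. Let $g_{j+1}$ be the
metric of $S$ at $\tau=\ell_{j+1}^2$, and let $z\in\mathcal D_{j+1}$. Proposition
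\ref{est}(d) gives a solution $s'$ over $P_{\ell/2}(z,0)$ which is within $\ell^{2m_j-C}$
of $\bar w$ in $L^1$. At the times just considered it is therefore within $\ell^{2m_j-C}$
of $S$ in $C^{20}$. Apply the monotonicity formula to the squared distance from $s'$,
starting at $\tau=2\ell_{j+1}^2$, with a cutoff at radius $\ell/4$. Over
$P_{\ell_{j+1}}(z,0)$ we get
$$|w-s'|\le\ell^{2m_j-C}+e^{-c/\sqrt\ell}\le\ell_{j+1}^{m_{j+1}} .$$
The bound on the derivatives has increased by at most $\ell$. This proves $(*)_{j+1}$.
\QED

\section{Separation of sheets}

We now show that a flow which almost avoids a strip of phases avoids it completely.
The reason is that the flux of the phase through a neck is the rate of change of a
symplectic area enclosed by the neck, and this area is quadratically small.

We consider a part over $B_2\times(-4,1)$, after a rescaling and a translation in time,
in one of two situations.
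\begin{enumerate}
\item[(I)] The coordinates are static and nearly Euclidean, and $E\le\delta/10$ is fixed.
The last two equations in (\ref{rel}) hold with $e=1$.
\item[(II)] The coordinates are Fermi coordinates of a reference flow, $|h|\le\Gamma E$,
and $E$ is small in terms of $\Gamma$.
\end{enumerate}

\begin{proposition}\label{gap}
There is $\varepsilon>0$, depending on $E$ in case (I) and on $\Gamma$ in case (II), with
the following property. Let $\mathbf n\in S^2$ and $v=\langle\mathbf n,J\rangle/E$. If
$$\iint_{(B_1\times(-1,1))\cap\{|v|<2\}}\big(1+E^{-2}|dJ|^2\big)\le\varepsilon,$$
then $|v|\ge1$ on $B_{1/2}\times(-\frac14,\frac14)$.
\end{proposition}

\pf Put $\jj=|dJ|/E$ and $\ee=1+e/E$, so that $\sup_t\int\ee^p\le C$. Let $Z_r$ be the set
where $|v|<2r$ over $B_r\times(-r^2,r^2)$, and let $Y(r)=\iint_{Z_r}(1+\jj^2)$. We prove
\begin{equation}\label{DG}
Y(r-4d)\le Cd^{-C}Y(r)^{1+c},\qquad \tfrac12\le r-4d<r\le1 .
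\end{equation}
De Giorgi's iteration then gives $Y(\frac12)=0$. Write $Y=Y(r)$ and $Z=Z_{r-d}$. Constants
may now depend polynomially on $1/d$. We may assume that $Y$ is smaller than any fixed
power of $d$, since otherwise (\ref{DG}) is trivial.

{\it Step 1. Terms of higher order.} By (\ref{rel}),
\begin{equation}\label{v}
(\partial_t-\Delta)v=|dJ|^2v+O(\jj+\ee),\qquad |V|\le CE(\jj+\ee).
\end{equation}
Let $m(t)$ be the area of $Z$ at time $t$, and write $Y=\int Y_t\,dt$. Differentiating the
integral of a cutoff in $(x,t,v)$ gives $m(t)\le CY^{1/2}$. The Sobolev inequality
(\ref{lower}), applied to the same cutoff, gives $m(t)\le C_qY_t^q$ for every $q\ge1$. So
the integral of $\ee^2$ over $Z$ at time $t$ is at most $Cm(t)^\nu\le CY^{\nu/4}Y_t$. Hence
\begin{equation}\label{Y1}
Y_1:=\iint_Z\ee(\ee+\jj)\le CY^{1+\nu/8}.
\end{equation}
Let $l(t)$ be the integral of $1+\jj$ over $Z$ at time $t$. Then $\int l\,dt\le Y_1$.

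{\it Step 2. The flux.} Let $\chi=\chi(v)$ increase from $0$ to $1$, with $\chi'$ even,
supported in $|v|<2(r-d)$, and at least $c$ on $|v|\le2(r-3d)$. For a time dependent
$2$-form $\gamma$ with compact support in $B_{r-d}\times\{|t|<(r-d)^2\}$, define
$$\G(\gamma)=\int dt\int_{\Sigma_t}\big(\partial_t\chi\,\gamma-d\chi\wedge\iota_V\gamma\big).$$
We have
$$\frac d{dt}\int_{\Sigma_t}\chi\gamma=\int_{\Sigma_t}\big(\partial_t\chi\,\gamma
-d\chi\wedge\iota_V\gamma+\chi(\iota_Vd\gamma+\partial_t\gamma)\big).$$
With all suprema taken along the flow, it follows that
\begin{equation}\label{G1}
|\G(\gamma)|\le C|\gamma|_{C^1},\qquad
|\G(d\beta)|\le C\int l(t)\sup_{\Sigma_t}|\partial_t\beta|\,dt .
\end{equation}
If the forms are cut off sharply in time, one adds the corresponding boundary terms. For
self-dual $\gamma$, (\ref{v}) and an integration by parts give
\begin{equation}\label{G2}
|\G(\gamma)|\le C\iint_Z\Big[\big(|\langle\gamma,J\rangle|+E|\gamma|\big)(\jj^2+\ee^2)
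+\jj\,|\nabla\gamma|\Big],
\end{equation}
where $\nabla\gamma$ is the derivative along $\Sigma_t$ of the components of $\gamma$.

Let $\phi$ be a cutoff which is $1$ over the cylinder of $Z_{r-3d}$ and is supported over
that of $Z_{r-2d}$. We compute $\G(\phi\mathbf n)$. Its first term is
$E\iint\phi\,\partial_t(\chi_1(v))$, where $\chi_1(v)=\int_{-\infty}^vx\chi'(x)dx$ is
nonpositive and has compact support. Since $\partial_td\mu=(-|V|^2+O(1+|V|))d\mu$, this
term is at most $CEY_1$. For the second term, (\ref{rel}) gives
$$\iota_V\mathbf n=E*dv-(1-E^2v^2)\,d\vartheta+O(e),$$
where $\vartheta$ is the longitude of $J$ about the axis $\mathbf n$. It is single valued on
$Z$, because $J$ lies in the cap, and we can arrange $|\vartheta|\le CE$. An integration by
parts shows that $d\vartheta$ contributes $O(EY_1)$. Thus
$$E\iint\phi\,\chi'|\nabla v|^2\le|\G(\phi\mathbf n)|+CEY_1 .$$
Next let $\zeta(v)$ be a cutoff which decreases in $|v|$. The function $\Phi(J)/E^2$ is
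bounded, and on the support of $\zeta$,
$$(\partial_t-\Delta)\big(\zeta^2\Phi(J)/E^2\big)
\le-c\,\zeta^2\jj^2+C|\nabla v|^2+C\ee(\ee+\jj).$$
Integrating against a cutoff gives $Y(r-4d)\le CE^{-1}|\G(\phi\mathbf n)|+CY_1$. It remains
to prove
\begin{equation}\label{goal}
|\G(\phi\mathbf n)|\le CEY^{1+c}.
\end{equation}

We shall work at a scale $\ell$ which is a small power of $Y$. A {\it resolution} of a form
$\gamma$ is an identity $\gamma=d\beta+\gamma^++\gamma'$, valid near the flow, such that
$\gamma^+$ is self-dual, $\beta$ and $\gamma^+$ are compactly supported in $B_{r-d}$ and
bounded in $C^1$ by $\ell^{-C}$, and $|\gamma'|_{C^1}\le CEY^3$ along the flow. The exponents
$C$ will not depend on which power of $Y$ is chosen for $\ell$.

{\it Step 3. Integrality.} Consider a time interval of length about $\ell^2$. Let $\pi$ be a
smooth time independent map with bounded gradient, which maps an open subset of the flow
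properly to a square of side about $\ell$. Let $\varphi_0$ be a standard bump $2$-form of
integral one on the square, and suppose that $\pi^*\varphi_0$ has a resolution. We claim that
every $2$-form $\varphi$, compactly supported in the square and in the time interval, with
$|\partial_t\varphi|\le C\ell^{-2}$, satisfies
\begin{equation}\label{int}
|\G(\pi^*\varphi)|\le\ell^{-C}Y_1 .
\end{equation}
Let $n(x,t)$ be the signed sum of $\chi$ over $\pi^{-1}(x)$. Both $\int|D_xn|$ and
$\int\operatorname{dist}(n,\mathbf Z)\,dx$ are at most $Cl(t)$. By the Poincar\'e inequality
there is an integer $n(t)$ with $\int|n(x,t)-n(t)|\,dx\le Cl(t)$. The change of
$\int n\varphi_0$ between two times $t_1$ and $t$ is $\G(1_{[t_1,t]}\pi^*\varphi_0)$. By
(\ref{G1}) and (\ref{G2}), it is at most $\ell^{-C}(Y+l(t_1)+l(t))$. Choose $t_1$ with
$l(t_1)\le\ell^{-C}Y$. Then $|n(t)-n(t_1)|\le\frac12+\ell^{-C}l(t)$. Since the left side is an
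integer, it is at most $2\ell^{-C}l(t)$. Finally
$\G(\pi^*\varphi)=-\int dt\int(n-n(t_1))\,\partial_t\varphi$, which gives (\ref{int}).

{\it Step 4. The case $Y\le E^{N_0}$,} where $N_0$ is fixed at the end of this step. This
includes case (I). Put $\ell=Y^{c_1}$. By a partition of unity in time, we work on intervals
of length $\varepsilon_1^2\ell^2$, with $\varepsilon_1$ a small constant. As in Lemma
\ref{unique}(a), during such an interval the flow lies in the
$C\varepsilon_1\ell$-neighborhood $\mathcal U$ of a single slice.

First, every $\gamma$ whose derivatives of parabolic order $j$ are $O(\ell^{-j})$ has a
resolution with $|\gamma^+|\le C\ell^{-1/2}$. Indeed, the anti-self-dual part $d^-$ of $d$ on
$1$-forms has surjective symbol. So $d^-\mathcal P=1-\mathcal Q$, where $\mathcal P$ has order
$-1$, $\mathcal Q$ is smoothing, and both depend smoothly on $t$ and have kernels supported near
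the diagonal. Let $\zeta$ be a cutoff at scale $\ell$ which is $1$ near $\mathcal U$. Its
support has volume at most $C\ell^2$. Let $\gamma_0$ be the anti-self-dual part of $\gamma$, and
put
$$\gamma_{j+1}=\mathcal Q(\zeta\gamma_j),\qquad \beta=\sum_{j<k}\mathcal P(\zeta\gamma_j).$$
Near $\mathcal U$ we have $d^-\beta=\gamma_0-\gamma_k$. Each step gains a factor $C\ell^2$, so
$\gamma_k$ is an admissible remainder for large $k$. The Schauder estimate in $C^{1/2}$ gives
$|d\beta|\le C\ell^{-1/2}$.

Next we deform $\mathcal U$ into the $2$-skeleton of the cubical grid of side $\ell$, following
Federer and Fleming \cite{FF}. By (\ref{basic}) and (\ref{lower}), within one cube
$\mathcal U$ is covered by $C\varepsilon_1^{-2}$ balls of radius $\varepsilon_1\ell$. So each
$4$-cube has a center of projection at distance $c\ell$ from $\mathcal U$, with $c$ independent
of $\varepsilon_1$. After the radial projections from these centers, each $3$-face has such a
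center, if $\varepsilon_1$ is small. We obtain a $C$-Lipschitz map which moves points by at most
$C\ell$ and maps $\mathcal U$ to the $2$-skeleton. Let $\Psi$ act on each coordinate by a smooth
monotone function which collapses a small neighborhood of each point of $\ell\mathbf Z$ to that
point. Mollify the Lipschitz map and compose it twice with $\Psi$, and call the result $\Pi$.
Along the flow, $\Pi^*(\phi\mathbf n)$ is a sum of at most $C\ell^{-4}$ forms to which Step 3
applies, one for each $2$-face. The homotopy formula gives
$$\phi\mathbf n-\Pi^*(\phi\mathbf n)=d\beta+\ell\gamma,$$
where the derivatives of $\beta$ and $\gamma$ of parabolic order $j$ are $O(\ell^{-j})$. Resolve
$\gamma$, use (\ref{G1}), (\ref{G2}) and (\ref{int}), and sum over the time intervals. We get
$$|\G(\phi\mathbf n)|\le C\ell^{1/2}Y+\ell^{-C}(Y_1+Y^3).$$
Choose $c_1$ small, and then $N_0$ large. Since $E\ge Y^{1/N_0}$, (\ref{goal}) follows from
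(\ref{Y1}).

{\it Step 5. The case $Y>E^{N_0}$.} We are in case (II). Put $\ell=Y^{c_2}$, with $c_2$ so small
that $E\le\ell^2$. Here we construct resolutions by Taylor expansion in $h$. On flat $\R^4$ the
operator $d^-d^*$ on anti-self-dual forms is a multiple of the Laplacian, which is surjective on
homogeneous polynomials in $h$. So every anti-self-dual form which is a homogeneous polynomial
of degree $j$ in $h$ is $d^-$ of a $1$-form of degree $j+1$. Hence, if the anti-self-dual part of
$\gamma$ vanishes on $S$, we can remove it to any fixed order in $h$ by subtracting $d\beta$ with
$\beta=O(|h|^2)$. This does not enlarge the support in $(y,t)$. Since $|h|\le\Gamma E$ and
$Y>E^{N_0}$, it gives a resolution.

We may assume $|\langle\mathbf n,J_0\rangle|\le CE$, as otherwise $Z$ is empty. The component of
$\phi\mathbf n$ orthogonal to $J_0$ agrees on $S$ with the differential of a $1$-form which is
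linear in $h$. So $\phi\mathbf n$ has a resolution with
$$|\partial_t\beta|\le CE,\qquad \gamma^+=\phi\langle\mathbf n,J_0\rangle J_0+O(|h|),\qquad
|\nabla\gamma^+|\le CE\ee .$$
Take a partition of unity $\varphi_\CC$ subordinate to parabolic cubes of size $\ell$ in $(y,t)$.
By Proposition \ref{est}(c), the flow over $\CC$ splits into at most $C$ parts $W$, on each of
which $\langle\gamma^+,J_0\rangle$ is within $CE\ell^\nu$ of a constant $c_W=O(E)$. The form
$\varphi_\CC\Omega_S+d(\varphi_\CC h_1dh_2)$ equals $\varphi_\CC J_0$ on $S$. So
$\varphi_\CC\Omega_S$ has a resolution with $\gamma_\CC^+=\varphi_\CC J_0+O(E/\ell)$. Step 3
applies on $W$ with $\pi=y$, and shows that the contribution of $W$ to $\G(\gamma_\CC^+)$ is at
most $\ell^{-C}(Y_1+Y^3)$. On $W$ we have
$$|\langle\varphi_\CC\gamma^+-c_W\gamma_\CC^+,J\rangle|\le CE\ell^\nu .$$
Apply (\ref{G2}) to these differences and sum. We get
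$$|\G(\phi\mathbf n)|\le CE\big(\ell^\nu Y+\ell^{-C}(Y_1+Y^3)\big),$$
which gives (\ref{goal}) for small $c_2$. \QED

A {\it model} is either a limit as in Lemma \ref{cone} which consists of at least two distinct
planes, all through a line $L$, or a blow-up of the form (\ref{sheets}), with $L$ the $y_1$-axis.
In the first case the sheets are the planes, and we put $E_i=1$.

\begin{proposition}\label{split}
Suppose that a sequence of rescalings converges to a model. Over any relatively compact open
subset of $\{t\le0\}\setminus(L\times\{0\})$, the flows eventually split into parts which converge
to the distinct sheets. The phase $J$, or $\psi$ in the case of a blow-up, converges locally
uniformly on each part.
\end{proposition}

\pf By Lemma \ref{unique}(b) it suffices to split the flows locally. The last assertion then follows
as in Lemma \ref{blow}(b). The splitting is clear where the sheets are disjoint. At a point where they
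meet we have $t<0$, and their phases are distinct. Choose finitely many great circles which separate
these phases pairwise and keep distance $3cE_i$ from all of them. We apply Proposition \ref{gap} to each
circle, with $E=cE_i$, on a two-sided cylinder of small radius $r$. The signs of the functions $v$ then
define the parts.

To check the hypothesis, note that the phase converges uniformly away from the intersection of the
sheets. So the measure of $\{|v|<2\}$ tends to zero. For planes, $\iint|dJ|^2\to0$ by Lemma \ref{cone}.
For a blow-up, (\ref{rel}) gives $(\partial_t-\Delta)|\psi|^2=-2|\nabla\psi|^2+o(1)$ in $L^1_{loc}$.
Testing with a cutoff shows that the measures $E_i^{-2}|dJ|^2$ converge to those of the smooth sheets,
which give mass $O(r^4)$ to the cylinder. After rescaling to unit size this mass is $O(r^2)$, while
$\Gamma$ does not depend on $r$. \QED

\section{Proof of Main theorems}

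Call $x$ a {\it tame} point of a local flow if, near $(x,T)$, the flow is a disjoint union of finitely
many parts for each of which $x$ is infinitely flat. By Proposition \ref{uc} and White's theorem, tame
points are regular and form an open set. Points with $\Theta\le1$ are tame. We shall estimate the set of
points which are not tame.

\begin{proposition}\label{cont}
Let $K$ be a compact connected set with more than one point, on which a local flow has constant density
$Q$. If some point of $K$ is not infinitely flat, then the flow splits at a point of $K$.
\end{proposition}

\pf {\it Step 1. Choice of a model.} By Dini's theorem the Gaussian ratios converge to $Q$ uniformly on
$K$. So Lemma \ref{cone} applies to all sequences of rescalings about points of $K$. Let $K_i$ be the
rescaled sets and $K_\infty$ their Hausdorff limit, which is unbounded. The limit flow is a cone about
each point of $K_\infty$. Thus it is either a multiple plane, or a model with $K_\infty\subset L$. If a
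model occurs, fix such a sequence.

Otherwise $\fl(x,r)=o(r)$ uniformly on $K$. Let $\mathcal B$ be the set of nonzero blow-ups with centers in
$K$. It is not empty, by Lemma \ref{trace}. Each $u\in\mathcal B$ vanishes on $K_\infty\times\{0\}$.
Indeed, near a point where $u$ has two distinct values, the flows consist of parts of degree less than $Q$
with disjoint images, so their densities are less than $Q$. Hence Proposition \ref{model} applies. Among the
elements with the least growth rate $k$, choose one with the largest number of distinct sheets, and fix a
sequence converging to it. Again $K_\infty\subset L$.

In both cases let $m$ be the number of sheets and $m_j$ their multiplicities. Since $K$ is connected, we can
move the centers along $K_i$ so that $K_i$ contains a continuum which crosses $B_{10}$ from one end of $L$
to the other.

{\it Step 2. Continuing the splitting.} Put
$$\mathcal O_n=\bigcup_{0\le l\le n}B_{1+2^{-l/2}}\times(-16,-4^{-l}).$$
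By Proposition \ref{split}, for each $n$ and large $i$ the flow over $\mathcal O_n$ splits into parts
$A_1,\dots,A_m$. Suppose that for some large $i$ this splitting extends to all $\mathcal O_n$. By the
monotonicity formula, $A_j$ has density at most $m_j<Q$ at $0\in K_i$. So the flow splits there, and we are
done.

Otherwise there is a last index $n_i$ to which it extends, and $s_i=2^{-n_i}\to0$. Local extensions patch
together by Lemma \ref{unique}(a). So there is a point $X_i$, with $|X_i|\le1+(s_i/2)^{1/2}$, such that the
splitting does not extend over
\begin{equation}\label{bad}
B_{10s_i}(X_i)\times(-2s_i^2,-s_i^2/4).
\end{equation}
Let $x_i\in K_i$ be nearest to $X_i$, and put $d_i=|X_i-x_i|+s_i$. If $d_i$ stays away from zero, then the sets
(\ref{bad}) stay away from $L\times\{0\}$, and Proposition \ref{split} and Lemma \ref{unique}(a) provide the
extension. So $d_i\to0$. The parts $A_j$ are defined on
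\begin{equation}\label{horn}
\{|x-x_i|<c|t|^{1/4},\ -16<t<-d_i^2\}.
\end{equation}

\smallskip
{\it Claim. If $r_i\to0$ and $r_i\ge d_i$, then a subsequence of the rescalings about $x_i$ by $r_i$ converges
to a model, and for $t<-1$ the parts $A_j$ converge to its distinct sheets.}
\smallskip

Assume the claim. For large $i$ and all $r\in[d_i,1]$, the set $K_i\cap B_{10r}(x_i)$ is then within $r/100$ of a
line through $x_i$. If it contains a continuum crossing $B_{4r}(x_i)$ from one end of this line to the other, the
same is true with $r/2$ in place of $r$. So this holds down to $r=d_i$. Rescale about $x_i$ by $d_i$. Now $K_\infty$
contains $L\cap B_2$. Since $x_i$ is a nearest point, the sets (\ref{bad}) stay away from $L\times\{0\}$. Proposition
\ref{split} gives a splitting which agrees with $(A_j)$ at time $-2$. By Lemma \ref{unique}(a) it extends $(A_j)$ over
(\ref{bad}). This is a contradiction, and it remains to prove the claim.

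{\it Step 3. The claim for planes and for $k=1$.} In these cases the phase of $A_j$ is within $o(E_i)$ of a constant
$J_j$ on compact subsets of $\{t<0\}$, in the scale of Step 2. Let $\Phi_j$ be the convex function centered at $J_j$. By
(\ref{rel}),
$$(\partial_t-\Delta)\Phi_j(J)\le C\kappa(e^2+E_i^2),\qquad\kappa\to0 .$$
Apply the monotonicity formula on $A_j$ from a time $-\varepsilon$, with a cutoff adapted to (\ref{horn}), and use
Proposition \ref{est}(b) if $k=1$. The cutoff contributes at most $CE_i^2e^{-c/\sqrt\varepsilon}$. Since $\varepsilon$ is
arbitrary,
\begin{equation}\label{phase}
|J-J_j|=o(E_i)\quad\mbox{on }A_j\cap P_{Rr_i}(x_i,0)\cap\{t<-r_i^2\}
\end{equation}
for each $R$. The Gaussian ratios of $A_j$ at $x_i$ are at most $m_j+o(1)$ at small scales, and they add up to at least
$Q-o(1)$. So no $A_j$ disappears in the limit. In the case of planes this proves the claim, because planes through a common
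line are determined by their phases.

For $k=1$ we first show that $\fl(x_i,r)\le CE_ir$ for all $r\le1$. If not, choose scales which nearly maximize
$\fl(x_i,r)/r$. They tend to zero, and they give an element of $\mathcal B$ with growth rate at most $1$ and amplitude
$E_i'\gg E_i$. It has the form (\ref{sheets}). So the phases of its sheets over the same point differ by $cE_i'$, contrary to
$|J-J_0|\le CE_i$. Hence there is a blow-up at the scales $r_i$ with amplitude $E_i$, and it is zero or of the form
(\ref{sheets}) with $k=1$. Its sheets are distinguished by their phases, so the claim follows from (\ref{phase}) and Lemma
\ref{blow}(b).

{\it Step 4. The claim for $k\ge2$.} Keep the coordinates $(z,w)$ of the fixed sequence, translated to $x_i$, and fix a small
$\varepsilon>0$. Call a small dyadic scale $r\ge d_i$ {\it good} if there is a reference flow $s$ on $P_{4r}$ with the following
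property: the flow is within $\varepsilon E_ir^k$ of the union of the graphs $s+E_ia_j\mathsf p_k$, and for $t<-r^2$ each $A_j$ is
within this distance of the $j$-th graph. Every fixed small dyadic scale is good for large $i$.

Let $r_i\to0$, $r_i\ge d_i$, and suppose that all small dyadic scales larger than $r_i$ are good. Since $k\ge2$, the slopes of their
reference flows are $o(1)$. Lemma \ref{blow}(a) gives a nonzero blow-up with amplitude $E_ir_i^{k-1}$ and growth rate at most $k$. By
Proposition \ref{model} it is a model. It has at least $m$ distinct sheets because $\varepsilon$ is small, and at most $m$ by the choice
in Step 1. So each $A_j$ converges to a single sheet $u_j$. We show that $u_j=a_j\mathsf p_k$. Applied to the largest scale which is not
good, this shows that all scales are good. Applied again, it proves the claim.

Let $\bar w_j$ be the average of $A_j$. Let $\eta_r$ be the parabolic dilation of a fixed bump function, of integral one and supported in
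$B_r\times(-9r^2,-4r^2)$. Put
$$\mathsf b(r)=\int(\bar w_j-\bar w_l)\,D_z^k\eta_r\,dz\,dt .$$
For $r\ge r_i$ let $R=r^{1-c}$, with $c$ small. The cylinder of size $R$ with top at $t=-r^2$ lies in (\ref{horn}). Proposition
\ref{est}(d), applied there to $A_j$ and $A_l$, gives $\bar w_j-\bar w_l=v+v'$ with
$$|D^{k+1}v|+R|D^k\partial_tv|\le CE_i/R,\qquad \|v'\|_{L^1}\le CE_i^2R^{2k+3}.$$
Since $2k+3>k+4$,
$$|\mathsf b(r)-\mathsf b(2r)|\le CE_i\,r/R+CE_i^2R^{2k+3}r^{-k-4}\le CE_ir^c .$$
Sum from $r_i$ to a fixed scale $r$, divide by $E_i$, and let $i\to\infty$ and then $r\to0$. We get
$D^k(u_j-u_l)=(a_j-a_l)D^k\mathsf p_k$. The $u_j$ are homogeneous caloric polynomials of degree $k$ with average zero. So
$u_j=a_j\mathsf p_k$. \QED

Before proving Main Theorem 1 we need two lemmas. The first is the only place where the topology of $\Sigma$ is used.

\begin{lemma}\label{ann}
Let $\varrho$ be the distance from a point $x_0$, and let $r_{i+1}\le10^{-8}r_i$. For all but finitely many $i$, there are times
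arbitrarily close to $T$ at which $\Sigma_t\cap\{r_i/4<\varrho<4r_i\}$ is covered by disjoint annuli of $\Sigma$. Each annulus lies in
$\{10^{-3}r_i<\varrho<10^3r_i\}$, and has one boundary circle in $\{\varrho<r_i/4\}$ and the other in $\{\varrho>4r_i\}$.
\end{lemma}

\pf By the constancy theorem, a cycle in a spherical shell which is supported in finitely many planes through the center is conical. So
Lemma \ref{cone} and (\ref{lower}) give an $a_0>0$ with the following property. If $a_1<a_0$ and $t$ is close to $T$, then every point of
$\Sigma_t$ with $\varrho=a\in[a_1,a_0]$ can be joined, within $\{a/4<\varrho<4a\}$, to points with $\varrho=a/2$ and $\varrho=2a$.

For a regular value $a\in[10a_1,a_0/10]$, take the components of $\{\varrho\le a\}\subset\Sigma$ which meet $\{\varrho\le a_1\}$. Add the
components of their complement which do not meet $\{\varrho\ge a_0\}$, and call the result $W(a)$. Then
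$\{\varrho\le a/4\}\subset W(a)\subset\{\varrho<4a\}$. By the area bounds, $W(a)$ and its complement have boundedly many components. So the
Euler characteristic of $W(a)$ is bounded, independently of $a$, $a_1$ and $t$.

For $b\ge100a$, each component of $W(b)\setminus\operatorname{int}W(a)$ meets both $\partial W(a)$ and $\partial W(b)$. It is therefore an
annulus, or it has negative Euler characteristic. Take $a$ near $r_i/100$ and $b$ near $100r_i$. At a given time the second case occurs for
at most $C$ of the indices in the allowed range. Since $a_1$ is arbitrary, at most $C$ indices can fail at all times close to $T$. \QED

\begin{lemma}\label{comp}
Suppose that the points of a ball $B$ which are not tame for a local flow form a totally disconnected set of zero area. Then the limit in $B$
is a sum $\sum m_jC_j$ of positive cycles, called its components, with these properties.
\begin{enumerate}
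\item[(a)] Any limit, as $t\to T$, of connected components of the slices in $B$ is a combination of the $C_j$ with nonnegative integer
coefficients.
\item[(b)] Suppose that, along a sequence $t\to T$, the slices near a point $x\in B$ split into parts which converge to the $m_jC_j$. Then the
flow near $(x,T)$ splits into parts with these limits.
\end{enumerate}
\end{lemma}

\pf Suppose that two of the discs at a tame point have contact of infinite order there. By Lemma \ref{trace}, this point is infinitely flat for
the union of the two parts. By Proposition \ref{uc}, the discs coincide near it. So the germs of these discs form a Hausdorff surface, on which
the multiplicity is locally constant. Let the $C_j$ be the currents defined by its connected components.

The boundary of $C_j$ is a flat cycle supported on the set of points which are not tame. So it can be cut into compactly supported cycles of
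arbitrarily small diameter. Let $Z$ be one of them, and let $\pi$ be a linear projection to $\R^2$. Then $\pi_*Z$ bounds a compactly supported
$L^1$ function. Cutting $Z$ further, we see that this function vanishes outside the null set $\pi(\operatorname{spt}Z)$. So $\pi_*Z=0$ for all
$\pi$. Thus the Fourier transform of $Z$ vanishes, and $C_j$ is a cycle. By (\ref{lower}) the family $(C_j)$ is locally finite. Property (a)
follows from the constancy theorem, applied in each part at the tame points.

For (b), choose a small neighborhood $U$ of $x$ whose boundary consists of tame points. By Lemma \ref{unique}(b), the splittings at these points
patch together, over a neighborhood of $\partial U$ and for $t$ close to $T$, into a splitting indexed by $j$. At a late time of the given
sequence, it agrees with the given splitting of the slice. Over a short time interval we carry the latter along by the identity map of $\Sigma$,
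and it still agrees with the former near $\partial U$. The length of this interval is uniform on compact subsets of $[0,T)$, so we can continue up
to time $T$. The extension of a splitting from $\partial U$ to $U$ is unique, as the slices have no closed component in $U$. So the parts have the
stated limits. \QED

\begin{proposition}\label{acc}
Suppose that the hypothesis of Lemma \ref{comp} holds near $x_0$. Let $x_i\to x_0$, with $r_i=|x_i-x_0|>0$. Suppose that the rescalings about $x_0$
by $r_i$ converge to a cone $\mathcal C$, and the rescaled points $x_i$ to $x_\infty$. Let $q$ be the density of $\mathcal C$ at $x_\infty$. Then
infinitely many $x_i$ are tame, in each of the following cases:
\begin{enumerate}
\item[(1)] $\Theta(x_i)=q$ for all $i$;
\item[(2)] at most one plane of $\mathcal C$ contains $x_\infty$;
\item[(3)] $\cos\alpha\ge1-\varepsilon_0$ for $t$ near $T$, where $\varepsilon_0$ is universal.
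\end{enumerate}
\end{proposition}

\pf We may assume $q>0$. Pass to a subsequence for which Lemma \ref{ann} applies and the rescalings of the whole flow converge. The link of this limit
is a finite graph, and we count $x_\infty$ as a vertex. By a {\it wedge} we mean a cycle made of two half-planes of multiplicity one, bounded by the
line through $x_\infty$. Fix a small $\varepsilon>0$.

At the times of Lemma \ref{ann}, taken close enough to $T$, each rescaled annulus lies in a thin neighborhood of the limit cone. This neighborhood
retracts onto the graph. Lift the annulus to the covering space which corresponds to the image of its fundamental group. The covering graph has at most
one circuit, and the core of the annulus generates its fundamental group. So the lifted annulus has degree $\pm1$ over the edges of the circuit, and degree
$0$ over all other edges. At most two edges of the circuit meet at a vertex. By positivity, the connected components of the slices in
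$B_{2\varepsilon r_i}(x_i)$ which meet $B_{\varepsilon r_i}(x_i)$ therefore subconverge, after rescaling, to wedges.

For fixed $i$, let $t\to T$ along a subsequence of these times. The connected components converge to finitely many cycles $D_a$. These also subconverge to
wedges as $i\to\infty$. Apply Lemma \ref{comp} in $B_{2\varepsilon r_i}(x_i)$, and consider only the $C_j$ which meet $B_{\varepsilon r_i/2}(x_i)$. A wedge is
not a sum of two nonzero positive cycles. So by (\ref{lower}), for large $i$ each $D_a$ contains at most one of these $C_j$, with coefficient one, and each of
these $C_j$ is close to a wedge. Grouping the connected components accordingly, we can apply Lemma \ref{comp}(b). Near $(x_i,T)$ the flow splits into parts with
limits $m_jC_j$.

The multiplicities in the tangent cones of $m_jC_j$ are divisible by $m_j$. We claim that, for large $i$, the density of the $j$-th part at $x_i$ is $m_j$ or $0$.

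In case (1), each $C_j$ passes through $x_i$. Otherwise, rescale about $x_i$ by its distance from $x_i$, which is $o(r_i)$. Lemma \ref{cone} applies because
$\Theta(x_i)=q$. So $C_j$ converges to a nonzero conical cycle at distance $1$ from the vertex, which is absurd. Thus the $j$-th part has density at least $m_j$. Since
the $C_j$ converge to wedges, $\sum m_j=q=\Theta(x_i)$, and the claim follows.

In cases (2) and (3) there is a constant $J_1$ with $\langle J,J_1\rangle\ge1-2\varepsilon_0$ on these $C_j$. In case (2) this comes from Proposition \ref{est}(a). For a
universal $\varepsilon_0$, such a cycle which has area ratio at most $3/2$ in a nearly Euclidean ball has area ratio at most $3/2$ in the concentric ball of half the radius.
Otherwise a limit would be a holomorphic cycle whose area ratio is $3/2$ at all intermediate radii. It would be conical there, with an integer area ratio. Since $C_j$ is close to
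a wedge, we can iterate this down to $x_i$, and the claim follows.

A part with limit $m_jC_j$ and density $m_j$ at $x_i$ has only multiple planes as tangent flows. In any blow-up about $x_i$, the multiplicities of the values at $t=0$ are divisible
by $m_j$. So $u(\cdot,0)$ is single valued, and hence zero. By Lemma \ref{trace}, $x_i$ is infinitely flat for this part. Thus $x_i$ is tame. \QED

We can now prove the theorems.

\vspace{.1in}

\noindent {\bf Main Theorem 1 } {\it For a symplectic mean curvature flow of closed surfaces in a compact K\"ahler-Einstein surface, with $T<\infty$:
\begin{enumerate}
\item[(i)] $\mathcal S$ is compact and at most countable;
\item[(ii)] $\mathcal S$ is finite if $\cos\alpha\ge1-\varepsilon_0$ for $t$ near $T$;
\item[(iii)] at an accumulation point of $\mathcal S$, some tangent flow has two or more distinct planes through a common line, with multiplicities adding up to at least three.
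\end{enumerate}}

\vspace{.1in}

\pf The set $\mathcal S$ is closed by definition. We prove by induction on $Q$ that, for every local flow, all but countably many points of the open set $\{\Theta\le Q\}$ are tame.
This is true for $Q=1$. Assume it for $Q-1$.

If the flow splits at a point of density $Q$, then near that point both parts have density less than $Q$, and the inductive hypothesis applies to them. So, up to a countable set, the points
of $\{\Theta\le Q\}$ which are not tame form the set
$$\mathcal Z=\{x:\ \Theta(x)=Q,\ x\mbox{ is not tame, the flow does not split at }x\}.$$
This set is closed in $\{\Theta\le Q\}$, and none of its points is infinitely flat. By Proposition \ref{cont} it contains no continuum with more than one point.

The set $\mathcal Z$ also has zero area. Otherwise it has a point of Lebesgue density one at which the limit has a tangent plane. The rescalings of $\mathcal Z$ about this point converge to the
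whole plane. As in Step 1 of Proposition \ref{cont}, every blow-up there vanishes identically at $t=0$, contrary to Lemma \ref{trace}.

Thus the hypothesis of Lemma \ref{comp} holds in $\{\Theta\le Q\}$. Suppose that distinct points $x_i\in\mathcal Z$ converge to $x_0\in\mathcal Z$. In the notation of Proposition \ref{acc}, the
monotonicity formula gives $Q=\Theta(x_i)\le q\le\Theta(x_0)=Q$. Case (1) then gives a contradiction. So $\mathcal Z$ is discrete, and hence countable. This completes the induction and proves (i).

Now Proposition \ref{acc} applies to every sequence of distinct singular points converging to a point $x_0$, after passing to a subsequence. Case (3) proves (ii). In general, case (2) shows that at least two
distinct planes of $\mathcal C$ contain the line through $x_\infty$. Case (1) shows that $q>\Theta(x_i)\ge2$ for large $i$. This proves (iii). \QED

\vspace{.1in}

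\noindent {\bf Main Theorem 2 } {\it For an almost calibrated Lagrangian mean curvature flow of closed surfaces in a compact Calabi-Yau surface, with $T<\infty$, the set $\mathcal S$ is compact and at most countable.
It is finite if $\cos\theta\ge1-\varepsilon_0$ on $\Sigma_0$, or if all Gaussian densities at time $T$ are less than three.}

\vspace{.1in}

\pf Let $\Omega$ be the parallel holomorphic $2$-form, so that $\Omega|_{\Sigma_t}=e^{i\theta}d\mu_t$ with $\cos\theta>0$. Then $\operatorname{Re}\Omega$ is the K\"ahler form of another parallel complex structure for the
same Ricci-flat metric. For this structure the flow is symplectic, with $\cos\alpha=\cos\theta$. The minimum of $\cos\theta$ does not decrease, since $(\partial_t-\Delta)\cos\theta=|H|^2\cos\theta$. Now apply Main Theorem 1.
\QED

\end{document}
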